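\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,bbm,esint,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\ii}{\mathbbm{i}}
\newcommand{\Ot}{\widetilde{O}}

\begin{document}

\title[On side lengths of corners in low dimensions]{On side lengths of corners in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Durcik, Kova\v{c}, and Rimani\'{c} showed that a set of positive upper Banach density in $\R^d\times\R^d$ contains corners $(x,y)$, $(x+s,y)$, $(x,y+s)$ with every sufficiently large value of $\|s\|_{\ell^p}$, provided that $1<p<\infty$, $p\neq2$, and $d$ is large in terms of $p$. We prove this for all $d\geq2$, which is best possible. More generally, we prove the same statement for $k$-element corners and $k$-term arithmetic progressions whenever $d\geq k-1$, in the optimal range of exponents $p\neq1,2,\ldots,k-1,\infty$. The main ingredient is a multilinear smoothing inequality for $\ell^p$-spheres.
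\end{abstract}

\maketitle

\section{Introduction}
A measurable set $A\subseteq\R^D$ has \emph{upper Banach density}
\[
\overline{\delta}_D(A):=\limsup_{N\to\infty}\sup_{x\in\R^D}N^{-D}\big|A\cap(x+[0,N]^D)\big|.
\]
When $D\geq2$, positivity of this quantity forces $A$ to realize all large Euclidean distances \cite{Bou86,FM86,FKW90}. Bourgain \cite{Bou86} noticed that nothing of the kind holds for the gaps $s$ of progressions $x$, $x+s$, $x+2s$: by the parallelogram law, a union of annuli can avoid an unbounded set of gap lengths. Cook, Magyar, and Pramanik \cite{CMP17} discovered that in high dimensions the obstruction disappears once the gaps are measured by $\|s\|_{\ell^p}=(\sum_i|s_i|^p)^{1/p}$ with $1<p<\infty$, $p\neq2$. Durcik, Kova\v{c}, and Rimani\'{c} strengthened their result as follows.

\begin{theorem}[from \cite{DKR18}]\label{thm:old}
Let $p\in(1,\infty)\setminus\{2\}$. There is a number $d_p$ such that, if $d\geq d_p$ and $A\subseteq\R^d\times\R^d$ has positive upper Banach density, then for every sufficiently large $\lambda$ the set $A$ contains a corner $(x,y)$, $(x+s,y)$, $(x,y+s)$ with $\|s\|_{\ell^p}=\lambda$.
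\end{theorem}

Two problems remained. The first, which goes back to \cite{CMP17}, is to find the least admissible $d_p$. The second, raised in \cite[Section~4]{DKR18}, is to treat $k$-term progressions and \emph{$k$-element corners}
\begin{equation}\label{eq:corner}
(x_1,x_2,\ldots,x_{k-1}),\ (x_1+s,x_2,\ldots,x_{k-1}),\ \ldots,\ (x_1,x_2,\ldots,x_{k-1}+s),
\end{equation}
where $x_i,s\in\R^d$. The examples in \cite{CMP17,DKR18} exclude $p=1,2,\ldots,k-1,\infty$. For the other exponents and $d\geq2^{k+3}(k+p)$, Durcik and Kova\v{c} \cite{DK22} showed that the gap lengths of $k$-term progressions in a set $A\subseteq[0,1]^d$ fill an interval whose length is bounded below in terms of $|A|$. They asked \cite[Problem~4]{DK22} whether, in high dimensions, a set of positive upper Banach density realizes all large gap lengths. Our main result settles both problems.

\begin{theorem}\label{thm:main}
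Let $k\geq3$, $d\geq k-1$, and $p\in(1,\infty)\setminus\{2,\ldots,k-1\}$. If a measurable set $A\subseteq(\R^d)^{k-1}$ has positive upper Banach density, then for every sufficiently large $\lambda$ it contains a corner \eqref{eq:corner} with $\|s\|_{\ell^p}=\lambda$.

More generally, let $M_1,\ldots,M_k\colon\R^d\to\R^D$ be linear maps and let $A\subseteq\R^D$ satisfy $\overline{\delta}_D(A)>0$. For every sufficiently large $\lambda$ there are $x\in\R^D$ and $s\in\R^d$ such that $x+M_1s,\ldots,x+M_ks\in A$ and $\|s\|_{\ell^p}=\lambda$.
\end{theorem}

Progressions correspond to $M_is=(i-1)s$. The case $k=3$ says that one can take $d_p=2$ for every $p$, both in Theorem~\ref{thm:old} and in the theorem of \cite{CMP17}. This is optimal, since on the line the $1/10$-neighborhood of $\Z$ misses all distances in $\Z+1/2$. For $k\geq4$ we do not know whether the threshold $k-1$ can be lowered.

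The restriction on the dimension in \cite{CMP17,DKR18,DK22} arises when the surface measure of the sphere is compared with its mollification in a Gowers norm. We work instead with the norm that the counting problem itself defines. For a compactly supported complex measure $\mu$ on $\R^d$ put
\[
\|\mu\|_{(k)}:=\sup\Big|\int_{([0,1]^d)^{k-1}}\int_{\R^d}f_k(x)\prod_{i=1}^{k-1}f_i(x_1,\ldots,x_i+s,\ldots,x_{k-1})\,d\mu(s)\,dx\Big|,
\]
the supremum being over Borel functions with $|f_i|\leq1$. Let $\tau_u$ denote translation by $u$. By a \emph{spherical measure} we mean the surface measure of $\{\|s\|_{\ell^p}=1\}$ multiplied by a nonnegative smooth function that vanishes near the coordinate hyperplanes.

\begin{theorem}\label{thm:analytic}
Let $k\geq2$, $d\geq\max\{2,k-1\}$, and $p\in(1,\infty)\setminus\{1,\ldots,k-1\}$. For every spherical measure $\sigma$ on $\R^d$ there are $C,c>0$ such that
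\[
\|\sigma-\tau_u\sigma\|_{(k)}\leq C|u|^c\quad\text{for all }u\in\R^d.
\]
\end{theorem}

The proof is an induction on $k$. A section of an $\ell^p$-sphere by a hyperplane $s_2=\textup{const}\cdot s_1$ is a linear image of an $\ell^p$-sphere, so at the cost of one dimension the induction hypothesis lets us replace $\sigma$ by Lebesgue measure. When $k=3$ and $d=2$ there is no dimension to spare, and we use a sum-product argument in the ring of dual numbers instead.

Several ideas are borrowed. The splitting of the count into a smooth and a singular part comes from \cite{Bou86,CMP17}. Reducing a smoothing inequality to a sublevel set estimate for measurable functions is the strategy of Christ \cite{Chr20,Chr22} and of Christ, Durcik, and Roos \cite{CDR21}. Our reduction uses a simple form of the degree lowering of Peluse and Prendiville \cite{Pel19,PP24}, a method applied to discrete corners in \cite{KKL24}. The use of ratio sets follows the sum-product literature \cite{BKT04,GKZ21}. Finally, \cite{DKR18,DK22} lacked cancellation estimates over arbitrary sequences of scales when $k\geq4$. Estimates of this type have recently been obtained in \cite{DDRST26}. They do not address the dimension, and we do not need them: Austin's version \cite{Aus10} of Tao's norm convergence theorem \cite{Tao08a} suffices.

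Section~\ref{sec:analytic} derives Theorem~\ref{thm:analytic} from a sublevel set estimate, which is proved in Section~\ref{sec:sublevel}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:comb}, and Section~\ref{sec:remarks} comments on the remaining dimensions.

\section{The analytical part: Proof of Theorem~\ref{thm:analytic}}\label{sec:analytic}
All sets and functions are Borel. The letters $C,c$ denote positive constants that change from line to line. They, and the constants in $\lesssim$, $\sim$, and $O(\cdot)$, may depend on $k,d,p,\sigma$ and on the parameters $n,R,S$ below. Several arguments involve a number $0<\delta\leq1/2$. In these, $A\lessapprox B$ and $A=\Ot(B)$ mean $|A|\leq\delta^{-C}B$, and a property holds for \emph{many} points if it holds on a set of measure $\gtrapprox1$.

We write $\Sigma z=z_1+\cdots+z_n$, $\theta_t=(1,t)$, and $\theta_t^\perp=(-t,1)$. In each dimension we fix a smooth even probability density $\varphi$ supported in the unit ball, with $\textup{L}^1$-normalized dilates $\varphi_\varepsilon$. We set $\Delta_hg(u)=g(u)\overline{g(u+h)}$ and $\widehat g(\eta)=\int g(u)e^{-2\pi\ii u\cdot\eta}du$. The Gowers norms on $\R$ are given by $\|g\|_{\textup{U}^2}=\|\widehat g\|_{4}$ and $\|g\|_{\textup{U}^{j+1}}^{2^{j+1}}=\int\|\Delta_hg\|_{\textup{U}^j}^{2^j}dh$.

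A \emph{cylinder product} in $n$ variables is a function $F_1\cdots F_n$, where $|F_i|\leq1$ and $F_i$ does not depend on the $i$-th variable. For a measure $\mu$ on $\R^d$ define $\mu^{[n]}$ on $(\R^d)^n$ by
\[
\int F\,d\mu^{[n]}:=\int_{(\R^d)^{n-1}}\int_{\R^d}F(z',s-\Sigma z')\,d\mu(s)\,dz'.
\]
An affine change of variables shows that $\|\mu\|_{(n)}$ is the supremum of the absolute value of this integral over cylinder products $F$, with $z'$ restricted to a unit cube. The cube can be replaced by any set of diameter $O(1)$ at the cost of a constant. The norm is invariant under translations and coordinate reflections, and it is at most the total variation. Since $e^{2\pi\ii\zeta\cdot\Sigma z}$ is a cylinder product, we have $\|g\mu\|_{(n)}\leq\|\widehat g\|_1\|\mu\|_{(n)}$. Consequently, for $g$ supported in a fixed ball,
\begin{equation}\label{eq:weight}
\|g\sigma-\tau_u(g\sigma)\|_{(n)}\lesssim\|g\|_{\textup{C}^{d+1}}\big(|u|+\|\sigma-\tau_u\sigma\|_{(n)}\big).
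\end{equation}
If $L$ ranges over a compact family of injective linear maps $\R^{d-1}\to\R^d$, then freezing the components of $z'$ orthogonal to the range of $L$ gives
\begin{equation}\label{eq:push}
\|L_*\mu\|_{(n)}\lesssim\|\mu\|_{(n)}.
\end{equation}

Put $q=p/(p-1)$. We parametrize a quarter of the unit $\ell^p$-circle by its slope $t>0$:
\[
\gamma(t):=(1+t^q)^{-1/p}(t^{q-1},-1),\qquad\gamma'(t)=\varrho(t)\theta_t,\qquad\varrho(t):=(q-1)t^{q-2}(1+t^q)^{1/q-2}.
\]
By strict convexity, the \emph{chord map} $(t,t')\mapsto\gamma(t')-\gamma(t)$ is injective off the diagonal. Its Jacobian is $\varrho(t)\varrho(t')|t-t'|$.

We work simultaneously in two models. Each consists of a space $Z$ with Lebesgue measure, a slope function $t(z)\sim1$, a class of \emph{products} $Z\to\mathbb{C}$, and a class of \emph{sums} $Z\to\R^2$. Fix $R\geq2$ and put $I=[1/R,R]$.
\begin{itemize}
\item \emph{The curved model}, for $p\neq2$. Here $Z=[-R,R]^2\times I$ and the slope of $z=(x,t)$ is $t$. Products are the functions $f(x)g(x+\gamma(t))$ with $|f|,|g|\leq1$. Sums are the functions $\xi(x+\gamma(t))-\alpha(x)$ with arbitrary $\xi,\alpha\colon\R^2\to\R^2$.
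\item \emph{The flat model}, for $n\geq2$ and $p\notin\{1,\ldots,n\}$. Here $Z=\{z\in[-R,R]^n:\Sigma z\geq1/R\}$ and $t(z)=\beta(\Sigma z)^{p-1}$, where $\beta\in I$. All estimates will be uniform in $\beta$. Products are cylinder products. Sums are sums of arbitrary $\R^2$-valued functions, each of which omits one of the variables $z_i$.
\end{itemize}

\begin{proposition}\label{prop:sublevel}
In both models, for every sum $\Psi=(\Psi_1,\Psi_2)$ and every $\varepsilon>0$,
\[
\big|\big\{z\in Z:|\Psi(z)\cdot\theta_{t(z)}|\leq\varepsilon,\ 1/2\leq|\Psi_2(z)|\leq3\big\}\big|\lesssim\varepsilon^c.
\]
\end{proposition}

We postpone the proof to Section~\ref{sec:sublevel}. Let $\Omega=[-S,S]^2$. A \emph{pure kernel} is a function $K(z,v)$ on $Z\times\R^2$ that vanishes for $v\notin\Omega$ and is a product in $z$ for each $v$, with factors jointly Borel in $(z,v)$. A \emph{kernel} is a finite convex combination of pure kernels. We associate with it the Radon transforms
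\[
\rho_z:=\mathcal{R}_{t(z)}K(z,\cdot),\qquad\text{where}\quad\mathcal{R}_tf(u):=\int_\R f(r,u+tr)\,dr.
\]
The functions $\rho_z$ are uniformly bounded and supported in a fixed interval.

\begin{lemma}\label{lem:two}
In both models there is an integer $m\geq2$ such that, for all kernels and all $L\geq1$,
\begin{align}
\int_Z\|\rho_z\|_2^2\,dz&\lesssim\Big(\int_Z\|\rho_z\|_{\textup{U}^m}dz\Big)^c,\label{eq:gowers}\\
\int_Z\sup_{|\eta|\geq L}|\widehat{\rho_z}(\eta)|\,dz&\lesssim L^{-c}.\label{eq:freq}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Suppose that $|w|\leq1$ and $|\int_Z\int_\Omega Kw\,dv\,dz|\geq\delta$. We first eliminate $K$, which we may take to be pure for this purpose. Extend $w$ by zero to $z\notin Z$. In the flat model, $n$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\int_{(\R^n)^2}\Big|\int_\Omega\prod_{\omega\in\{0,1\}^n}\mathcal{C}^{|\omega|}w(z^\omega,v)\,dv\Big|\,dz^0dz^1\gtrapprox1,
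\end{equation}
where $z^\omega=(z_1^{\omega_1},\ldots,z_n^{\omega_n})$ and $\mathcal{C}$ is complex conjugation.

In the curved model consider the bounded operator
\[
Tg(x,v):=\int_Ig(x+\gamma(t),v)w(x,t,v)\,dt
\]
on $\textup{L}^2(\R^2\times\Omega)$. Let $g$ be the second factor of $K$, restricted to $[-R,R]^2+\gamma(I)$. Then $\|Tg\|_2\gtrsim\delta$, hence $\|T^*Tg\|_2\gtrsim\delta^2$ and $\|TT^*Tg\|_2\gtrsim\delta^4$. In
\[
T^*Tg(y,v)=\int_{I^2}\overline{w(y-\gamma(t_1),t_1,v)}\,w(y-\gamma(t_1),t_2,v)\,g(y-\gamma(t_1)+\gamma(t_2),v)\,dt_1dt_2
\]
we can therefore discard the region $|t_1-t_2|\leq c\delta^4$. On the rest we use $y_0=y-\gamma(t_1)+\gamma(t_2)$ as the variable of integration, which introduces a Jacobian factor $O(\delta^{-4})$ independent of $v$. By Minkowski's inequality we can fix $y_0$ and drop the factor $g(y_0,v)$. Expanding the square of the resulting $\textup{L}^2$-norm yields
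\begin{equation}\label{eq:cycle}
\int_{\R^2\times I^2}\Big|\int_\Omega w(x,t,v)W(x+\gamma(t),v)\,\overline{w(x,t',v)W(x+\gamma(t'),v)}\,dv\Big|\,dx\,dt\,dt'\gtrapprox1,
\end{equation}
where $W(y,v)=\overline{w(z_1(y),v)}\,w(z_2(y),v)$ for certain maps $z_1,z_2\colon\R^2\to\R^2\times I$.

To prove \eqref{eq:gowers} take $w(z,v)=\overline{\rho_z(v\cdot\theta_{t(z)}^\perp)}/2S$, so that $\int Kw\,dv=\|\rho_z\|_2^2/2S$. We use the generalized von Neumann inequality in the following form. If $L_0,\ldots,L_m$ are linear forms on $\R^2$ with bounded coefficients, $|\det(L_0,L_j)|\geq\lambda$ for $j\geq1$, and $g_0,\ldots,g_m$ are uniformly bounded and supported in a fixed interval, then
\[
\Big|\int_{\R^2}\prod_{j=0}^mg_j(L_jv)\,dv\Big|\lesssim\lambda^{-C}\|g_0\|_{\textup{U}^m}.
\]
(Choose $a_j\in\ker L_j$ with $L_0a_j=1$, replace $v$ by $v+\sum h_ja_j$, average over $h\in[0,1]^m$, and apply the Cauchy--Schwarz inequality $m$ times on a large torus.) The inner integrals in \eqref{eq:box} and \eqref{eq:cycle} have this form with $m=2^n+1$ and $m=7$ respectively, two of the factors coming from $\one_\Omega$. We let $g_0$ be the factor belonging to $z^0$, respectively to $(x,t)$. Outside a set of measure $O(\lambda)$, its slope is $\lambda$-separated from the other slopes. For the slopes of $z_j(x+\gamma(t))$ this is seen in the coordinates $(x+\gamma(t),t,t')$, and for the others it is immediate. Thus $1\lessapprox\lambda+\lambda^{-C}\int_Z\|\rho_z\|_{\textup{U}^m}dz$. Taking $\lambda$ to be a large power of $\delta$ gives \eqref{eq:gowers}.

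For \eqref{eq:freq}, by dyadic summation it suffices to show that $\int_Z|\widehat{\rho_z}(\eta(z))|dz\geq\delta$ implies $\delta\lesssim L^{-c}$ whenever $L\leq|\eta(z)|\leq2L$. Take
\[
w(z,v)=a(z)e^{-2\pi\ii\zeta(z)\cdot v},\qquad\zeta(z)=\eta(z)\theta_{t(z)}^\perp,
\]
with a suitable unimodular $a$, and put $\zeta=0$ off $Z$. The Fourier transform of $\one_\Omega$ is $O(|\cdot|^{-1})$. So \eqref{eq:box} implies $|\sum_\omega(-1)^{|\omega|}\zeta(z^\omega)|\lessapprox1$ for many $(z^0,z^1)\in Z^2$. Likewise, with $\xi=\zeta\circ z_1-\zeta\circ z_2$, \eqref{eq:cycle} implies
\[
\big|\zeta(x,t)-\xi(x+\gamma(t))-\zeta(x,t')+\xi(x+\gamma(t'))\big|\lessapprox1
\]
for many $(x,t,t')\in Z\times I$. Fixing $z^1$, respectively $t'$, we obtain a sum $\Psi$ such that $|\Psi(z)-\zeta(z)|\leq\delta^{-C}$ for many $z\in Z$. If $\delta^{-C}\geq L/2$ we are done. Otherwise Proposition~\ref{prop:sublevel} applies to $\Psi/L$ and gives $1\lessapprox L^{-c}$, as required.
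\end{proof}

\begin{proposition}\label{prop:radon}
In both models, $\int_Z\|\rho_z-\tau_u\rho_z\|_2^2\,dz\lesssim|u|^c$ for all kernels and all $|u|\leq1$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:radon}]
The functions $(\rho_z-\tau_u\rho_z)/2$ are associated with the kernel $K^u(z,v)=(K(z,v)-K(z,v-(0,u)))/2$, for which $S$ is replaced by $S+1$. By \eqref{eq:gowers} it is therefore enough to prove, for all $j\geq2$, all $S$, and all kernels, that
\begin{equation}\label{eq:lower}
\int_Z\|\rho_z-\tau_u\rho_z\|_{\textup{U}^j}\,dz\lesssim_j|u|^{c_j}.
\end{equation}
For $j=2$ this follows from \eqref{eq:freq} with $L=|u|^{-1/2}$, since
\[
\|\rho_z-\tau_u\rho_z\|_{\textup{U}^2}^4\lesssim(L|u|)^4+\sup_{|\eta|\geq L}|\widehat{\rho_z}(\eta)|^2.
\]
Assume \eqref{eq:lower} for some $j$. For $a\in\R^2$ the function $K(z,v)\overline{K(z,v+a)}$ is a kernel, and it vanishes unless $a\in2\Omega$. Its Radon transforms $\rho_z^a$ satisfy
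\[
\Delta_h\rho_z=\int_\R\rho_z^{(r,h+t(z)r)}\,dr.
\]
By the triangle inequality and the induction hypothesis,
\[
\int_Z\int_\R\|\Delta_h\rho_z-\tau_u\Delta_h\rho_z\|_{\textup{U}^j}\,dh\,dz\leq\int_{2\Omega}\int_Z\|\rho_z^a-\tau_u\rho_z^a\|_{\textup{U}^j}\,dz\,da\lesssim|u|^c.
\]
We average this against $\varphi_\lambda(u)$, $0<\lambda\leq1$. Since $\|g\|_{\textup{U}^j}^{2^j}\lesssim\|g\|_2$ for bounded $g$ with bounded support, we get
\[
\int_Z\|\rho_z\|_{\textup{U}^{j+1}}^{2^{j+1}}dz\lesssim\lambda^c+\int_Z\Big(\int_\R\|(\Delta_h\rho_z)*\varphi_\lambda\|_2^2\,dh\Big)^{1/2}dz\lesssim\lambda^c+\lambda^{-1/2}\int_Z\|\rho_z\|_{\textup{U}^2}\,dz.
\]
The last step uses Plancherel's theorem and
\[
\int|\widehat{\Delta_hg}(\eta)|^2dh=\int|\widehat g(\zeta)|^2|\widehat g(\zeta+\eta)|^2d\zeta\leq\|g\|_{\textup{U}^2}^4.
\]
Apply the resulting estimate to the kernel $K^u$, use the case $j=2$, and let $\lambda$ be a small power of $|u|$. This proves \eqref{eq:lower} for $j+1$.
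\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
We may assume $|u|\leq1$. For $k=2$, Plancherel's theorem bounds the norm by a multiple of $\sup_\zeta|(1-e^{-2\pi\ii u\cdot\zeta})\widehat\sigma(\zeta)|$. This is $O(|u|^{1/2})$, because the sphere has nonvanishing Gaussian curvature on the support of $\sigma$.

Let $k\geq3$, and assume the theorem for $n=k-1$. After splitting and reflecting $\sigma$ we may suppose that it is supported in $U=\{s_1>0>s_2\}$. Write $s=(s_1,s_2,s')$. The sphere is then a graph $s_2=\Gamma(s_1,s')$, with slope
\[
t(s):=(s_1/|s_2|)^{p-1}=\partial_1\Gamma(s_1,s'),
\]
and $\sigma$ has a smooth compactly supported density $b(s_1,s')$. Put $\psi=\varphi-\varphi_{1/2}$ on $\R$, and take $R$ and $S$ large.

\emph{Step 1: a square function estimate.} Let $K(z,v)$ be a cylinder product in $z\in(\R^d)^n$ for each $v\in\R^2$, with jointly Borel factors, vanishing unless $|z|\lesssim1$ and $v\in\Omega$. We claim that, for $0<\kappa<1$,
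\begin{equation}\label{eq:square}
\int\Phi_{t(\Sigma z)}(z)\,d\sigma^{[n]}(z)\lesssim\kappa^c,\qquad\text{where}\quad\Phi_t(z):=\|\mathcal{R}_tK(z,\cdot)*\psi_\kappa\|_2^2.
\end{equation}
If $d=2$, then $n=2$, and we can write $z=(-x,x+\gamma(t))$. As $\int\psi=0$, the claim follows from Proposition~\ref{prop:radon} in the curved model.

If $d\geq3$, define $L_t\colon\R^{d-1}\to\R^d$ by $L_t(a,s')=(a\gamma(t),s')$. These maps preserve the $\ell^p$-norm, and $(t,a,s')\mapsto L_t(a,s')$ is a diffeomorphism from $\{t,a>0\}$ onto $U$, with $t(L_t(a,s'))=t$. Hence
\[
\sigma\leq\int_I(L_t)_*\sigma'\,dt
\]
for a spherical measure $\sigma'$ on $\R^{d-1}$ supported in $\{a>0\}$. The induction hypothesis applies to $\sigma'$, because $d-1\geq\max\{2,n-1\}$. The identity
\begin{equation}\label{eq:expand}
|(\mathcal{R}_tK(z,\cdot)*\psi_\kappa)(u)|^2=\int_{\Omega^2}K(z,v)\overline{K(z,v')}\,\psi_\kappa(u-v\cdot\theta_t^\perp)\psi_\kappa(u-v'\cdot\theta_t^\perp)\,dv\,dv'
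\end{equation}
shows that, for fixed $t$, the function $\Phi_t$ is a superposition of cylinder products with total weight $O(1)$, uniformly in $\kappa$. By \eqref{eq:push} we can thus replace $\sigma'$ by $\sigma'*\varphi_\lambda$ with an error $O(\lambda^c)$. For small $\lambda$ the left-hand side of \eqref{eq:square} is then
\[
\lesssim\lambda^c+\lambda^{-d}\int_{\{\Sigma z\in B\}}\Phi_{t(\Sigma z)}(z)\,dz,
\]
where $B$ is a fixed compact subset of $U$. Freezing all coordinates of $z_1,\ldots,z_n$ except the first ones puts us in the flat model. Proposition~\ref{prop:radon} bounds the last integral by $O(\kappa^c)$, and \eqref{eq:square} follows by taking $\lambda$ to be a small power of $\kappa$.

\emph{Step 2: linearization.} Let $\sigma^\varepsilon$ have the density $b(s_1,s')\varphi_\varepsilon(s_2-\Gamma(s_1,s'))$. We will estimate $\nu=\sigma^\varepsilon-\sigma^{\varepsilon/2}$. Write $\varepsilon=\kappa\ell$ with $\kappa,\ell$ small. For $0\leq r\leq1$, the image of $d\sigma(s)\psi_\kappa(u')du'$ under
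\[
(s,u')\mapsto s+\ell(r,u'+t(s)r,0)
\]
has the density
\[
b(s_1-\ell r,s')\,\psi_\varepsilon\big(s_2-\Gamma(s_1-\ell r,s')-\ell r\,\partial_1\Gamma(s_1-\ell r,s')\big).
\]
By Taylor's formula this differs from $\nu$ by $O(\ell+\ell^2/\varepsilon)=O(\ell/\kappa)$ in total variation. So does its average $\widetilde\nu$ over $r\in[0,1]$.

Let $F(z,x)=F_k(z)F'(z,x)$ be a cylinder product in the $k$ variables $z_1,\ldots,z_n,x$, where $F'=F_1\cdots F_n$. Let $Q$ be the unit cube of $(\R^d)^n$. The function
\[
K_x(z,v):=\one_Q(z)\one_{[0,1]\times[-S,S]}(v)F'(z,x+\ell(v,0))
\]
is a cylinder product in $z$. For every $u\in[0,1]$ we have
\[
\int_Q\int F(z,s-\Sigma z)\,d\widetilde\nu(s)\,dz=\iint F_k(z)\big(\mathcal{R}_{t(s)}K_{s-\Sigma z-\ell ue_2}(z,\cdot)*\psi_\kappa\big)(u)\,d\sigma(s)\,dz.
\]
Average in $u$, take absolute values, and use $x=s-\Sigma z-\ell ue_2$ as a variable in place of $z_n$. It ranges over a bounded set. By the Cauchy--Schwarz inequality the last display is $O(\sup_xJ_x^{1/2})$, where
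\[
J_x:=\int_0^1\iint\big|\big(\mathcal{R}_{t(s)}K((z',s-\ell ue_2-\Sigma z'),\cdot)*\psi_\kappa\big)(u)\big|^2\,d\sigma(s)\,dz'\,du
\]
and $K((z',z_n),v):=K_x((z',z_n-x),v)$.

Expand the square by \eqref{eq:expand}. For fixed $u,v,v'$ we obtain a cylinder product integrated against $(\tau_{-\ell ue_2}(g\sigma))^{[n]}$, where $\|g\|_{\textup{C}^{d+1}}\lesssim\kappa^{-C}$. By \eqref{eq:weight} and the induction hypothesis for $\sigma$, removing the translation costs $O(\kappa^{-C}\ell^c)$. What remains is bounded by \eqref{eq:square}. Therefore
\[
\|\nu\|_{(k)}\lesssim\ell/\kappa+(\kappa^{-C}\ell^c+\kappa^c)^{1/2},
\]
which is $O(\varepsilon^c)$ if $\kappa$ is a small power of $\varepsilon$.

\emph{Step 3: summation.} For fixed $F$ the function $s\mapsto\int_QF(z,s-\Sigma z)dz$ is continuous, by continuity of translations in $\textup{L}^1_{\textup{loc}}$. Since $\sigma^\varepsilon\to\sigma$ weakly, summing over the scales $2^{-j}\varepsilon$ gives $\|\sigma-\sigma^\varepsilon\|_{(k)}\lesssim\varepsilon^c$. The total variation of $\sigma^\varepsilon-\tau_u\sigma^\varepsilon$ is $O(|u|/\varepsilon)$ for $u\in\R^d$, and we finish by choosing $\varepsilon=|u|^{1/2}$.
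\end{proof}

\section{The sublevel sets: Proof of Proposition~\ref{prop:sublevel}}\label{sec:sublevel}
We twice use a standard consequence of the Weierstrass preparation theorem. If $\Theta$ is real-analytic and not identically zero on a connected open set, and $B$ is a compact subset of it, then
\begin{equation}\label{eq:analytic}
|\{x\in B:|\Theta(x)|\leq\varepsilon\}|\leq C\varepsilon^c,
\end{equation}
with $C,c>0$ depending on $\Theta$ and $B$. Throughout this section $E$ denotes the set from Proposition~\ref{prop:sublevel}.

\begin{proof}[Proof of Proposition~\ref{prop:sublevel} in the flat model]
Fix a prime $N>p+2n$. Over any field, let $\mathcal{B}$ be the span of those functions on $\mathbb{F}_N^n$ that omit a variable. It has a basis consisting of the indicators of the sets $\{j:j_i=a_i\text{ for }i\in T\}$, where $T\subsetneq\{1,\ldots,n\}$ and $a_i\neq0$. For a function $m=(m_j)$ on $\mathbb{F}_N^n$, let $M(m)$ be the matrix of the map $(f,g)\mapsto f+mg$ from $\mathcal{B}^2$ to the functions on $\mathbb{F}_N^n$. Its $j$-th row is an affine function of $m_j$, with integer coefficients that do not depend on the field.

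Put $l=p-1$ if $p$ is an integer and $l=n$ otherwise, so that $n\leq l\leq N-n$. We claim that, over $\mathbb{F}_N$, this map is injective for $m_j=(\Sigma j)^l$. If not, then $\{g\in\mathcal{B}:mg\in\mathcal{B}\}$ is a nonzero $\mathbb{F}_N$-vector space. The group $\{a:\Sigma a=0\}$, whose order is a power of $N$, acts on it by translations. Counting orbits gives a nonzero fixed vector, which has the form $G(\Sigma j)$ for a polynomial $G$ of degree less than $N$. Elements of $\mathcal{B}$ are annihilated by taking one difference in each variable, so $\deg G<n$. But then $X^lG(X)$ has degree between $n$ and $N-1$, so $(\Sigma j)^lG(\Sigma j)\notin\mathcal{B}$, a contradiction.

It follows that some maximal minor $P(m)$ of $M(m)$ is nonzero at the integers $m_j=(\Sigma j)^l$, $j\in\{0,\ldots,N-1\}^n$. For a grid $\mathbf{z}=(z_{i,a})\in\R^{nN}$ put
\[
\Theta(\mathbf{z}):=P\Big(\big((z_{1,j_1}+\cdots+z_{n,j_n})^{p-1}\big)_j\Big).
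\]
This function is analytic on the convex set where all the sums are positive, and we claim that it is not identically zero. If $p$ is an integer, it is a polynomial that is nonzero at $z_{i,a}=a$. Otherwise, choose a grid with distinct positive sums $b_j$ and add $\zeta>0$ to every $z_{1,a}$. If $\Theta$ vanished identically, so would $P(((\zeta+b_j)^{p-1})_j)$. Analytic continuation in $\zeta$ around $-b_j$ multiplies the $j$-th argument alone by $e^{2\pi\ii p}\neq1$. Thus $P$ would vanish on a Cartesian product of two-element sets. Being affine in each variable, it would be zero, which is false.

By H\"older's inequality in each variable, the grids whose $N^n$ points $(z_{1,j_1},\ldots,z_{n,j_n})$ all lie in $E$ have measure $\gtrsim|E|^{N^n}$. On such a grid, $(\Psi_1,\beta\Psi_2)$ is a vector in $\mathcal{B}^2$ of length $\gtrsim1$ whose image under the corresponding matrix is $O(\varepsilon)$. Cramer's rule gives $|\Theta(\mathbf{z})|\lesssim\varepsilon$, and \eqref{eq:analytic} completes the proof.
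\end{proof}

In the curved model we will show that $\xi$ is close to a smooth function at many points. The key step is the next lemma. For differentiable $V$ it would express the fact that $\theta_m\cdot(\theta_m\cdot\nabla)V$ is quadratic in $m$.

\begin{lemma}\label{lem:quadratic}
Let $\eta>0$, $M\subseteq I$, $V\colon[0,1]^2\to\R^2$, and let $g\colon M\to\R$ satisfy $|g|\lesssim1$. Suppose that for many pairs $(y,y')\in[0,1]^4$ the slope $m$ of $y'-y$ belongs to $M$ and
\[
\big|(V(y')-V(y))\cdot\theta_m-g(m)(y_1'-y_1)\big|\leq\eta.
\]
Then there is a polynomial $P$ of degree at most $2$, with coefficients $\Ot(1)$, such that $g(m)=P(m)+\Ot(\eta)$ for many $m\in M$.
\end{lemma}

The proof uses sumset theory for bounded open sets $A\subseteq\R^2$ with $\eta\lessapprox|A|\lessapprox\eta$. For two such sets write $A\asymp B$ if $|A+B|\lessapprox\eta$. This relation passes to open subsets of measure $\gtrapprox\eta$. We need the following facts, whose continuous versions are in \cite[Sections 3--5]{Tao08b}. Every deduction below uses them a bounded number of times.
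\begin{itemize}
\item \emph{Ruzsa's estimates.} The relation $\asymp$ is transitive, and $A\asymp B$ implies $A\asymp-B$ and $A\asymp A+B$.
\item \emph{The Balog--Szemer\'{e}di--Gowers theorem.} If $\|\one_A*\one_B\|_2^2\gtrapprox\eta^3$, then there are open sets $A'\subseteq A$ and $B'\subseteq B$ of measure $\gtrapprox\eta$ such that $A'\asymp B'$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:quadratic}]
Describe the pairs by $(y,m,y_1')$ and fix a popular value of $y_1'$. Then $y'$ is determined by $m$ and $y\cdot\theta_m^\perp$, so there are functions $f_m\colon\R\to\R$ such that
\begin{equation}\label{eq:ridge}
V(y)\cdot\theta_m-g(m)y_1=f_m(y\cdot\theta_m^\perp)+O(\eta)
\end{equation}
for many $(y,m)$. By H\"older's inequality we can fix $m_1,m_2$ so that, for many $(y,m)$, relation \eqref{eq:ridge} holds at $y$ for all three slopes $m_1,m_2,m$, and their mutual distances are $\gtrapprox1$. We may subtract $y_1(l_0,l_1)$ from $V$ and $l_0+l_1m$ from $g$. Thus we can assume that $g(m_1)=g(m_2)=0$ and $|g|\lessapprox1$. Write
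\[
u_j=y\cdot\theta_{m_j}^\perp,\qquad m=(1-\omega)m_1+\omega m_2,\qquad\widetilde g=\frac{g(m)}{m_2-m_1}.
\]
Eliminating $V$, we find a set $M'\subseteq M$ of measure $\gtrapprox1$ such that for each $m\in M'$ we have $|\omega|,|1-\omega|\gtrapprox1$ and
\begin{equation}\label{eq:three}
(1-\omega)f_{m_1}(u_1)+\omega f_{m_2}(u_2)+\widetilde g\,(u_2-u_1)=f_m\big((1-\omega)u_1+\omega u_2\big)+\Ot(\eta)
\end{equation}
for many $(u_1,u_2)\in(-C,C)^2$. By Lusin's theorem we may take $f_{m_1},f_{m_2}$ to be continuous.

Identify $\R^2$ with the ring of dual numbers $u+v\iota$, where $\iota^2=0$, and call $u$ the real part. Call an element \emph{tame} if $|u|,|v|\lessapprox1$ and $|u|\gtrapprox1$. Multiplication by it scales area by $u^2$, so it preserves $\asymp$. Set
\[
A_j:=\{u+v\iota:|u|<C,\ |v-f_{m_j}(u)|<\eta\},\qquad\boldsymbol\omega:=\omega+\widetilde g\iota,
\]
and consider the tame elements
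\begin{equation}\label{eq:am}
\mathbf{a}_m:=\frac{\boldsymbol\omega}{1-\boldsymbol\omega}=\frac{\omega}{1-\omega}\Big(1+\frac{\widetilde g}{\omega(1-\omega)}\iota\Big),\qquad m\in M'.
\end{equation}
By \eqref{eq:three}, there is a set of pairs $(a_1,a_2)\in A_1\times A_2$ of measure $\gtrapprox\eta^2$ for which $(1-\boldsymbol\omega)a_1+\boldsymbol\omega a_2$ lies in a vertical neighborhood of the graph of $f_m$ having area $\Ot(\eta)$. The Cauchy--Schwarz inequality gives $\|\one_{A_1}*\one_{\mathbf{a}_mA_2}\|_2^2\gtrapprox\eta^3$. Hence there are open sets $A_j^m\subseteq A_j$ of measure $\gtrapprox\eta$ with $A_1^m\asymp\mathbf{a}_mA_2^m$.

The sets $A_1^m\times A_2^m$ have relative measure at least some $\lambda\gtrapprox1$ in $A_1\times A_2$. By the Cauchy--Schwarz inequality, a family of them whose pairwise intersections have relative measure at most $\lambda^2/2$ has at most $2/\lambda$ members. Considering a maximal such family, we find $m_0$ such that $|A_j^m\cap A_j^{m_0}|\gtrapprox\eta$, $j=1,2$, for a set of $m$ of outer measure $\gtrapprox1$. For these $m$ we have $A_j^m\asymp A_j^m\cap A_j^{m_0}\asymp A_j^{m_0}$. With $H:=A_2^{m_0}$ it follows that
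\[
\mathbf{a}_mH\asymp\mathbf{a}_mA_2^m\asymp A_1^m\asymp A_1^{m_0}\asymp\mathbf{a}_{m_0}H.
\]
As $H$ is open, $|\mathbf{a}H+\mathbf{a}_{m_0}H|$ is lower semicontinuous in $\mathbf{a}$. So $\mathbf{a}_mH\asymp\mathbf{a}_{m_0}H$ holds on a Borel set $M''\subseteq M'$ of measure $\gtrapprox1$. After dyadic pigeonholing, we can fix $m_*\in M''$ so that the elements $\mathbf{b}_m:=\mathbf{a}_m/\mathbf{a}_{m_*}$, $m\in M''$, have real parts in $[1/2,2]$. These real parts form a set $B$ of measure $\gtrapprox1$.

Call a tame element $\mathbf{b}$ a \emph{multiplier} if $\mathbf{b}H\asymp H$. The elements $1$ and $\mathbf{b}_m$ are multipliers. So are negatives, quotients, and tame differences of multipliers. Moreover,
\begin{equation}\label{eq:rigid}
\text{if a sum of $O(1)$ multipliers equals $v\iota$ with $v\in\R$, then }|v|\lessapprox\eta.
\end{equation}
Indeed, Ruzsa's estimates give $|H+v\iota H|\lessapprox\eta$. On the other hand, the set $H_0$ of real parts of $H$ has measure at least $|H|/2\eta\gtrapprox1$, and looking at vertical sections shows that $|H+v\iota H|\geq|v||H_0|^2$.

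Let $s\in[1/2,2]$ be arbitrary. By Fubini's theorem there is $w\in\R$ such that $w+sb\in B$ for many $b\in B$. Choosing two such $b$ at distance $\gtrapprox1$, we can write $s=(b_1-b_2)/(b_3-b_4)$ with $b_i\in B$ and $|b_3-b_4|\gtrapprox1$. The same expression in the corresponding elements $\mathbf{b}_m$ is a multiplier $s+\phi(s)\iota$, with bounds uniform in $s$.

Since $\phi$ is bounded and defined on the whole interval, a doubling argument like that of Hyers \cite{Hye41} applies. For each $s$ choose $j\in\{0,1,2\}$ with $2s-j\in[1/2,2]$. Then \eqref{eq:rigid} gives $|2\phi(s)-\phi(2s-j)|\lessapprox\eta$, and taking suprema shows that $\sup|\phi|\lessapprox\eta$. Another application of \eqref{eq:rigid} shows that each $\mathbf{b}_m$ is within $\Ot(\eta)$ of its real part. By \eqref{eq:am}, for $m\in M''$ the quantity $\widetilde g/(\omega(1-\omega))$ is within $\Ot(\eta)$ of its value at $m_*$. As $\omega$ is affine in $m$, this proves the lemma.
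\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sublevel} in the curved model]
We may assume $\varepsilon<1$ and $|E|>0$. Put $\delta=\min\{|E|,1/2\}$, and let $r\sim\varepsilon^{1/4}$ be the reciprocal of an integer. It suffices to reach a contradiction from $r\leq\delta^{C_0}$, where $C_0$ is a large constant.

We view $(x,t)\in E$ as an \emph{edge} from $x$ to $y=x+\gamma(t)$. Writing $b=\Psi_2(x,t)$, we have
\[
\xi(y)-\alpha(x)=b\,\theta_t^\perp+O(r^4),\qquad|b|\sim1.
\]
We will replace $E$ several times by a subset of measure $\gtrapprox1$. To \emph{prune} $E$ is to delete the edges at those $y$ for which $\{t:(y-\gamma(t),t)\in E\}$ has measure below $c|E|$. This keeps half of $E$, and afterwards any set of many endpoints $y$ carries many edges.

Call $y=x+\gamma(t)$ and $y'=x+\gamma(t')$ \emph{linked} if $(x,t)$ and $(x,t')$ are both edges. Off the diagonal, the map $(x,t,t')\mapsto(y,y')$ is injective with Jacobian $\sim|t'-t|\sim|y'-y|$. For linked points,
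\[
\xi(y')-\xi(y)=b'\theta_{t'}^\perp-b\,\theta_t^\perp+O(r^4)=O(1),\qquad y'-y=\int_t^{t'}\varrho(\tau)\theta_\tau\,d\tau.
\]
Since $\theta_t^\perp\cdot\theta_\tau=\tau-t$, we obtain
\begin{align}
(\xi(y')-\xi(y))\cdot\theta_{t'}&=-b\,(t'-t)+O(r^4),\label{eq:link1}\\
(\xi(y')-\xi(y))\cdot(y'-y)&=-\tfrac12(b+b')\varrho(t)(t'-t)^2+O\big(|t'-t|^3+r^4|t'-t|\big).\label{eq:link2}
\end{align}

\emph{Step 1: $\xi$ and $\alpha$ are nearly constant at scale $r^2$.} Prune $E$ and divide the plane into a grid of squares of side $r$. Each arc $x+\gamma(I)$ meets $O(1/r)$ squares. By the Cauchy--Schwarz inequality, the triples $(x,t,t')$ that link two points of one square have measure $\gtrapprox r$. Those with $|t-t'|\leq\delta^Cr$ can be discarded. Hence for $\gtrapprox r^{-2}$ squares $Q$ the linked pairs in $Q^2$ have measure $\gtrapprox r^4$.

In each such $Q$ apply the Cauchy--Schwarz inequality again and discard nearly collinear triples. This gives points $o_1,o_2\in Q$ and a set $Y_Q\subseteq Q$ of measure $\gtrapprox r^2$, whose points $y$ are linked to both $o_j$ and satisfy $|\det(y-o_1,y-o_2)|\gtrapprox r^2$. By \eqref{eq:link2},
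\[
(\xi(y)-\xi(o_j))\cdot(y-o_j)=O(r^2)\quad\text{on }Y_Q.
\]
If $y,\widetilde y\in Y_Q$ and $|y-\widetilde y|\lesssim r^2$, then subtraction gives $(\xi(y)-\xi(\widetilde y))\cdot(y-o_j)=O(r^2)$ for $j=1,2$. Thus $|\xi(y)-\xi(\widetilde y)|\lessapprox r$.

Keep only the edges ending in $\bigcup_QY_Q$, and repeat the argument with $x$ and $y$ interchanged and $-\gamma$ in place of $\gamma$. On the respective endpoints of the remaining edges, both $\xi$ and $\alpha$ now vary by $\Ot(r)$ within each square of the $r^2$-grid.

\emph{Step 2: $b/\varrho$ is quadratic in the slope.} A \emph{cell} consists of the edges with $y$ in a given square $Q$ of the $r^2$-grid and $t$ in a given interval $J$ of the $r^2$-grid. Within a cell $x$ lies in $O(1)$ grid squares, and we keep only the most popular one. Then we delete the cells of measure less than $\delta^Cr^6$. On each remaining cell $b=b_{Q,J}+\Ot(r)$, for a constant $b_{Q,J}=O(1)$.

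There are $\gtrapprox r^{-4}$ squares $Q$ that retain $\gtrapprox r^{-2}$ cells each. Fix one of them. In each of its cells, $x$ is confined to a set of area $r^4$, so the triples $(x,t,t')$ with both edges in the cell have measure $\gtrapprox r^8$. After discarding those with $|t-t'|\leq\delta^Cr^2$, we get a set of linked pairs $(y,y')$ of measure $\gtrapprox r^{10}$. The slope $m$ of $y'-y$ lies in $J$, so different cells give disjoint sets, and their union has measure $\gtrapprox r^8=|Q|^2$. For these pairs $y_1'-y_1=\varrho(m)(t'-t)(1+O(r^2))$, and \eqref{eq:link2} becomes
\[
(\xi(y')-\xi(y))\cdot\theta_m=-\frac{b_{Q,J}}{\varrho(m)}(y_1'-y_1)+\Ot(r^3).
\]
Rescale $Q$ to the unit square and $\xi$ by $r^{-2}$. Lemma~\ref{lem:quadratic} applies with $\eta=\Ot(r)$, with $M$ the part of $I$ covered by the retained intervals $J$. Its conclusion holds at some point of $\gtrapprox r^{-2}$ of these intervals, and hence throughout them. Keeping only the corresponding cells, we have on all remaining edges
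\begin{equation}\label{eq:quad}
b=\varrho(t)P_y(t)+\Ot(r),
\end{equation}
where $P_y$ is a polynomial of degree at most $2$, with coefficients $\Ot(1)$ depending only on $y$.

\emph{Step 3: $\xi$ is close to a smooth function.} Prune again. Arguing as in Step 1, but at unit scale, we find two points $o_1,o_2$ and many points $y$ linked to both, with
\[
y-o_j=\gamma(t_j')-\gamma(t_j),\qquad|t_1-t_1'|,\ |t_2-t_2'|,\ |t_1'-t_2'|\gtrapprox1.
\]
The last condition can be imposed because, given $y$ and $o_1$, the points $o_2$ with $|t_1'-t_2'|\leq\lambda$ have measure $O(\lambda)$. Subtracting $\xi(o_1)$ from both $\xi$ and $\alpha$, we may assume that $\xi(o_j)=O(1)$. By \eqref{eq:link1} and \eqref{eq:quad},
\begin{equation}\label{eq:solve}
\xi(y)\cdot\theta_{t_j'}=\xi(o_j)\cdot\theta_{t_j'}-\varrho(t_j)P_{o_j}(t_j)(t_j'-t_j)+\Ot(r),\qquad j=1,2.
\end{equation}
Apply the inverse function theorem to the chord map. On a disc of radius $\delta^C$ about any of these points $y$, the quantities $t_j,t_j'$ extend to smooth functions of $y$. Their derivatives up to order three are $\Ot(1)$, and $|t_1'-t_2'|\gtrapprox1$ persists. Choose such a disc whose concentric half contains many of the points $y$. On it solve the system \eqref{eq:solve} without its error terms, and multiply by a cutoff. We obtain $X\colon\R^2\to\R^2$ with $\|X\|_{\textup{C}^3}\lessapprox1$ such that $\xi(y)=X(y)+\Ot(r)$ on many edges. Keep only those edges.

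\emph{Step 4: differentiation.} For $x$ an endpoint of an edge put
\[
G_x(t):=\big(X(x+\gamma(t))-\alpha(x)\big)\cdot\theta_t.
\]
Then $|G_x'''|\lessapprox1$ on $I$, and $|G_x(t)|\lessapprox r$ for $(x,t)\in E$. Divide $I$ into intervals of length $\sim r^{1/3}$. Keep the edges $(x,t)$ for which the $x$-section of $E$ has relative measure at least $\delta^C$ in the interval containing $t$. This interval contains three points, at mutual distances $\gtrapprox r^{1/3}$, where $|G_x|\lessapprox r$. Taylor's formula and Lagrange interpolation give
\begin{equation}\label{eq:derivatives}
|G_x'(t)|+|G_x''(t)|\lessapprox r^{1/3}.
\end{equation}
Fix $y$ such that $(y-\gamma(t),t)$ is a remaining edge for many $t$. Define the polynomials
\[
A(t)=\theta_t\cdot(\theta_t\cdot\nabla)X(y),\quad B(t)=A'(t)+(\theta_t\cdot\nabla)X_2(y),\quad D(t)=\theta_t\cdot(\theta_t\cdot\nabla)^2X(y),
\]
whose degrees are at most $2$, $1$, and $3$. On the edges at $y$ the chain rule gives
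\[
G_x'(t)=\varrho A+b+\Ot(r),\qquad G_x''(t)=\varrho'A+\varrho B+\varrho^2D.
\]
(The vanishing of the last expression is Lie's classical condition for $(-X_2,X_1)$ to be an infinitesimal symmetry of the family of translates of $\gamma$.) Since $|b|\sim1$, the first formula and \eqref{eq:derivatives} show that $A$ has a coefficient of size $\gtrsim1$.

We claim that the nine functions
\begin{equation}\label{eq:nine}
t^j\varrho'\ \ (0\leq j\leq2),\qquad t^j\varrho\ \ (0\leq j\leq1),\qquad t^j\varrho^2\ \ (0\leq j\leq3)
\end{equation}
are linearly independent. Suppose that $A_0\varrho'/\varrho+B_0+D_0\varrho=0$ for polynomials $A_0,B_0,D_0$ with $\deg A_0\leq2$. In the variable $\zeta=\log t$ the function
\[
\frac{\varrho'(t)}{\varrho(t)}=\frac1t\Big(q-2+(1-2q)\frac{t^q}{1+t^q}\Big)
\]
is meromorphic on $\mathbb{C}$, whereas $\varrho$ has a branch point at $\zeta=\pi\ii/q$. Hence $D_0=0$. If $A_0\neq0$, then $\varrho'/\varrho$ is rational, so $t^q$ is rational and $q$ is an integer. Because $p\neq2$, we have $q\geq3$. But $A_0$ must vanish at all $q$ roots of $1+t^q$, which is impossible. So $A_0=B_0=0$, proving the claim.

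Let $\Theta(t_1,\ldots,t_9)$ be the determinant of the values of the functions \eqref{eq:nine} at $t_1,\ldots,t_9$. It is analytic on $(0,\infty)^9$ and not identically zero. If all $t_i$ are slopes of edges at $y$, then \eqref{eq:derivatives} and Cramer's rule give $|\Theta|\lessapprox r^{1/3}$. Now \eqref{eq:analytic} implies $1\lessapprox r^c$, which is false for large $C_0$.
\end{proof}

\section{The combinatorial part: Proof of Theorem~\ref{thm:main}}\label{sec:comb}
We prove the second assertion of Theorem~\ref{thm:main}, which contains the first. Removing a null set, we may assume that $A$ is Borel. Choose $\delta>0$ and cubes $Q_N$, with side lengths tending to infinity, such that $|A\cap Q_N|\geq\delta|Q_N|$. Define
\[
\mathcal{N}_N(s):=\fint_{Q_N}\prod_{i=1}^k\one_A(x+M_is)\,dx,
\]
where $\fint$ denotes the average. Translating $x$ by a bounded amount changes any such average by $o(1)$ as $N\to\infty$.

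\begin{lemma}\label{lem:mean}
After passing to a subsequence of $(Q_N)$, there is a number $\mathfrak{m}>0$ such that every continuous compactly supported $w\colon\R^d\to\R$ satisfies
\begin{equation}\label{eq:mean}
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\Big|\int\mathcal{N}_N(\lambda s)w(s)\,ds-\mathfrak{m}\int w\Big|=0.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
We use Furstenberg's correspondence principle, keeping the fractional part of $s$ as a parameter. Push forward the normalized Lebesgue measure on $Q_N\times[0,1)^d$ by
\[
(x,u)\mapsto\Big(\one_A\Big(x+M_iu+\sum_{j=1}^kM_ja_j\Big)\Big)_{1\leq i\leq k,\ (a_1,\ldots,a_k)\in(\Z^d)^k}.
\]
Along a subsequence these measures converge weakly to a shift-invariant probability measure $\mathbb{P}$ on $(\{0,1\}^k)^{(\Z^d)^k}$. Let $T_i$ be the $\Z^d$-action that shifts $a_i$, and let $f_i$ be the coordinate function indexed by $(i,0)$. For every $a\in\Z^d$,
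\[
\lim_{N\to\infty}\int_{a+[0,1)^d}\mathcal{N}_N(s)\,ds=\int\prod_{i=1}^kf_i\circ T_i^a\,d\mathbb{P}.
\]
Austin's theorem \cite[Theorem~1.1]{Aus10} states that, for commuting probability-preserving $\Z^d$-actions $T_i$ and bounded $f_i$, the averages of $\prod_if_i\circ T_i^a$ over any F\o lner sequence converge in $\textup{L}^2$, to a limit that does not depend on the sequence. Let $\mathfrak{m}$ be the integral of this limit. Using the sets $\lambda B\cap\Z^d$ we get \eqref{eq:mean} when $w$ is the indicator of a cube $B$. Continuous $w$ follow by approximation with step functions.

Positivity of $\mathfrak{m}$ follows by Varnavides' averaging \cite{Var59}. By the theorem of Furstenberg and Katznelson \cite{FK78}, there is $n$ such that every subset of $\{1,\ldots,n\}^k$ of density at least $\delta/2$ contains points $a,a+re_1,\ldots,a+re_k$ with $r\geq1$. Let $s\in[0,\lambda]^d$, and let $N$ be large in terms of $\lambda$. The density of
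\[
\Big\{a\in\{1,\ldots,n\}^k:x+\sum_ja_jM_js\in A\Big\}
\]
has average at least $3\delta/4$ over $x\in Q_N$. So it is at least $\delta/2$ for a proportion at least $\delta/4$ of the points $x$. Summing over the possible $a$ and $r$ gives $n^k\sum_{r=1}^n\mathcal{N}_N(rs)\geq\delta/5$. Averaging in $s$, and letting first $N$ and then $\lambda$ tend to infinity, we find that $n^{k+1}\mathfrak{m}\geq\delta/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every $\lambda>0$ and every compactly supported complex measure $\mu$,
\begin{equation}\label{eq:transfer}
\limsup_{N\to\infty}\Big|\int\mathcal{N}_N(\lambda s)\,d\mu(s)\Big|\leq\|\mu\|_{(k)}.
\end{equation}
To see this, take $z_1,\ldots,z_{k-1}\in[0,1]^d$, put $z_k=s-z_1-\cdots-z_{k-1}$, and replace $x$ by $x-\lambda\sum_jM_jz_j$ in the definition of $\mathcal{N}_N(\lambda s)$. The integrand becomes
\[
\prod_{i=1}^k\one_A\Big(x+\lambda\sum_{j=1}^k(M_i-M_j)z_j\Big),
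\]
which for each $x$ is a cylinder product in $z_1,\ldots,z_k$. Averaging over $z_1,\ldots,z_{k-1}$ gives \eqref{eq:transfer}.

Let $\sigma$ be a spherical probability measure. By Theorem~\ref{thm:analytic} we can fix $\varepsilon>0$ such that $\|\sigma-\sigma*\varphi_\varepsilon\|_{(k)}\leq\mathfrak{m}/3$. Apply \eqref{eq:transfer} to this difference and Lemma~\ref{lem:mean} to $w=\sigma*\varphi_\varepsilon$. For every sufficiently large $\lambda$ we obtain
\[
\liminf_{N\to\infty}\int\mathcal{N}_N(\lambda s)\,d\sigma(s)\geq\frac{\mathfrak{m}}3>0.
\]
Hence $\mathcal{N}_N(\lambda s)>0$ for some $N$ and some $s$ with $\|s\|_{\ell^p}=1$, which gives the required configuration.
\end{proof}

\section{Remarks on possible generalizations}\label{sec:remarks}
The measure $\sigma$ in the last proof can be supported in an arbitrarily small cap. Thus the side $s$ in Theorem~\ref{thm:main} may also be required to lie in any prescribed nonempty open cone.

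For $k=3$ the picture is now complete: the conclusion of Theorem~\ref{thm:old} holds exactly when $d\geq2$ and $p\notin\{1,2,\infty\}$. For $k\geq4$ our argument leaves the dimensions $2\leq d\leq k-2$ undecided. In Theorem~\ref{thm:analytic}, at least, the threshold cannot be made independent of $k$. Take $p=3/2$, and let $\sigma$ be a spherical probability measure in the positive orthant. The product
\[
P(s):=\prod_{\pm}\big(1\pm s_1^{3/2}\pm\cdots\pm s_d^{3/2}\big)
\]
over all choices of signs is a nonconstant polynomial of degree $3\cdot2^{d-1}$ that vanishes on the support of $\sigma$. If $k>3\cdot2^{d-1}$, then each monomial of $P(z_1+\cdots+z_k)$ omits some $z_i$, so $e^{\ii LP(\Sigma z)}$ is a cylinder product for every real $L$. Letting $L\to\infty$ and using the Riemann--Lebesgue lemma gives $\|\sigma-\sigma*\varphi_\varepsilon\|_{(k)}\geq1$ for all $\varepsilon>0$. The best threshold in Theorem~\ref{thm:analytic} that is valid for all admissible $p$ therefore lies between $\log_2k-O(1)$ and $k-1$. This example does not produce a set avoiding large corners, so Theorem~\ref{thm:main} itself might still hold for all $d\geq2$.

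\end{document}
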